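\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conj}{Conjecture}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\Sch}{\mathrm{Sch}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}

\title[Bochner-Riesz summability of operators]{Bochner-Riesz summability of Schatten class operators beyond the Stein-Tomas exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Bochner-Riesz means of all operators in the Schatten class $\cS^p$ on $L^2(\R^d)$, $d\ge2$, converge precisely above the classical critical index, provided that $|1/p-1/2|\ge 3/(6d+5)$. This range is larger than the Stein-Tomas range. The result follows from an estimate for Schur multipliers in every dimension $n\ge3$, which also applies to matrix-valued functions and to quantum tori. For paraboloids of any signature the method reaches the exponent $2(n+2)/n$, and it gives a matrix version of Wolff's Nikodym estimate.
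\end{abstract}
\maketitle

\section{Introduction}
Fourier inversion has a counterpart for operators on $L^2(\R^d)$. For $z=(x,\xi)\in\R^{2d}$, let $\rho(z)f(t)=e^{-\pi i x\cdot\xi}e^{2\pi i\xi\cdot t}f(t-x)$. A trace class operator $T$ is determined by its Fourier-Wigner transform $\F_W(T)(z)=\tr(T\rho(-z))$, and each $m\in L^\infty(\R^{2d})$ defines a Fourier-Wigner multiplier
\[
\mathfrak T_m(T)=\int_{\R^{2d}}m(z)\F_W(T)(z)\rho(z)\,dz .
\]
Following Samuelsen \cite{Sam}, we write $\|m\|_{\mathfrak M_p}$ for the norm of $\mathfrak T_m$ on the Schatten class $\cS^p$. To recover $T$ from its transform one uses the Bochner-Riesz means
\[
B^\delta_R=\mathfrak T_{m_\delta(\cdot/R)},\qquad m_\delta(z)=(1-|z|^2)_+^\delta,\qquad \delta>0,
\]
and asks whether $B_R^\delta T\to T$ in $\cS^p$ as $R\to\infty$.

For functions on $\R^n$, Herz \cite{Herz} showed that $m_\delta$ can be an $L^p$ multiplier only if
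\[
\delta>\delta(p):=n\left|\frac1p-\frac12\right|-\frac12 .
\]
The Bochner-Riesz conjecture asserts the converse. It is contained in the local smoothing theorem recently announced by OpenAI \cite{OAI}, which we do not use. Samuelsen \cite{Sam} proved that a compactly supported function is an $\cS^p$ multiplier if and only if it is an $L^p(\R^{2d})$ multiplier. Thus, for each fixed $R$, the boundedness of $B_R^\delta$ is the classical problem with $n=2d$.

This does not decide whether the means converge. The constants in \cite{Sam} depend on the support, and dilations of phase space are not symmetries of $\cS^p$. What convergence requires is a bound for a Schur multiplier. For $m\in C_b(\R^n)$, let $\|m\|_{\Sch_p}$ be the least constant $C$ such that
\[
\big\|\big(m(z_i-w_j)a_{ij}\big)\big\|_{\cS^p}\le C\|(a_{ij})\|_{\cS^p}
\]
for all finite matrices and all points $z_i,w_j\in\R^n$, with repetitions allowed. In Proposition \ref{prop:transfer} we show that $\sup_R\|m(\cdot/R)\|_{\mathfrak M_p}=\|m\|_{\Sch_p}$. The summability problem is therefore the even-dimensional case of the following conjecture.

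\begin{conj}[Completely bounded Bochner-Riesz conjecture]\label{conj}
If $1<p<\infty$ and $\delta>\max\{\delta(p),0\}$, then $\|m_\delta\|_{\Sch_p}<\infty$.
\end{conj}

The problem goes back to the work of Chen, Xu and Yin on quantum tori \cite{CXY}, where the sufficient condition $\delta>(n-1)|1/p-1/2|$ was obtained. Lai \cite{Lai} proved the conjecture for $n=2$, which settles $d=1$, and Lai and Liu \cite{LL} have since proved operator-valued local smoothing in the plane. In higher dimensions there is a weak type $(1,1)$ estimate at the critical index \cite{LaiWeak}, and an $\cS^4$-valued restriction theorem in $\R^3$ \cite{SS}. We refer to \cite{dlS,Parcet} for connections with the von Neumann algebras of higher rank lattices. Our main result gives the exact order of summability for a range of $p$ in every dimension.

\begin{theorem}\label{thm:main}
Let $d\ge2$, $n=2d$ and $\delta>0$, and let $1<p<\infty$ satisfy
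\[
\left|\frac1p-\frac12\right|\ge\frac{3}{6d+5}.
\]
Then $B^\delta_RT\to T$ in $\cS^p$ for every $T\in\cS^p$ if and only if $\delta>\delta(p)$. In that case $\sup_{R>0}\|m_\delta(\cdot/R)\|_{\mathfrak M_p}<\infty$.
\end{theorem}

It is a consequence of the next theorem, in which $n$ may be odd.

\begin{theorem}\label{thm:schur}
Let $n\ge3$ and $1<p<\infty$. Then $\|m_\delta\|_{\Sch_p}<\infty$ whenever
\begin{equation}\label{eq:range}
\delta>\max\left\{\delta(p),\ \frac{3n-5}{6}\left|\frac1p-\frac12\right|\right\}.
\end{equation}
In particular, Conjecture \ref{conj} holds for $\max\{p,p'\}\ge 2+12/(3n-1)$.
\end{theorem}

The Stein-Tomas exponent is $2+12/(3n-3)$. For $n=3$ and $n=4$ it equals $4$ and $10/3$, while Theorem \ref{thm:schur} reaches $7/2$ and $34/11$. We do not prove Conjecture \ref{conj} for the remaining values of $p$.

The norm $\|m\|_{\Sch_p}$ dominates the norm of the Fourier multiplier $m$ on $L^p(\R^n;\cS^p)$ by \cite{CS}. It also dominates the norm of the multiplier $m|_{\mathbb Z^n}$ on every quantum torus, by \cite{NR,CXY}. Since it is invariant under dilations, we obtain the following.

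\begin{corollary}
Let $n\ge3$ and $1<p<\infty$, and assume \eqref{eq:range}. Then the Bochner-Riesz means of order $\delta$ are uniformly bounded and converge strongly on $L^p(\R^n;\cS^p)$, and on $L^p(\mathbb T^n_\theta)$ for every $\theta$.
\end{corollary}

When the sphere is replaced by a paraboloid, we reach the exponent which Lee \cite{Lee} obtained for functions from Tao's bilinear restriction theorem \cite{Tao}. No assumption on the signature is needed.

\begin{theorem}\label{thm:flat}
Let $n\ge3$, let $q$ be a real quadratic form on $\R^{n-1}$, and let $\psi\in C_c^\infty(\R^n)$. If $2(n+2)/n\le\max\{p,p'\}<\infty$ and $\delta>\delta(p)$, then
\[
\big\|\psi(\xi)(\xi_n-q(\xi'))_+^\delta\big\|_{\Sch_p}<\infty .
\]
\end{theorem}

The proofs use neither wave packets nor a restriction theorem. We estimate a matrix $W$ through the product $WW^*W$, and split the middle factor into a piece which interacts weakly with the left factor and a piece which interacts weakly with the right factor. The splitting is possible because of a scalar $L^2$ estimate for a Radon transform between two spheres. The argument is modelled on Wolff's hairbrush \cite{Wolff} and on its oscillatory version in \cite{Tao}, and the Whitney decomposition is a two-parameter form of the one in \cite{TVV}.

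\section{Preliminaries}
\subsection{Schatten classes}
We write $\|\cdot\|_p$ for the norm of $\cS^p$, $s_j(A)$ for the singular values of $A$, and $\circ$ for the entrywise product. If $A_{IJ}$ are the blocks of $A$ with respect to partitions of the rows and of the columns, then interpolation between $p=2$ and $p=\infty$ gives
\begin{equation}\label{eq:blocks}
\sum_{I,J}\|A_{IJ}\|_p^p\le\|A\|_p^p,\qquad 2\le p<\infty .
\end{equation}
For any matrices $A,B$ and any $s>0$, the min-max principle gives
\begin{equation}\label{eq:rank}
\#\{j:s_j(A)>s\}\le\rank(A-B)+s^{-2}\|B\|_2^2 .
\end{equation}
Schatten classes and the spaces $L^p([0,1];\cS^p)$ interpolate like $L^p$ spaces, by both the real and the complex method \cite{PX}.

Implicit constants never depend on the size of a matrix. A family of functions is \emph{uniformly smooth} if the derivatives of each order are uniformly bounded. On a bounded cube, such a function of several groups of variables has a rapidly convergent Fourier series, and each term is a product of functions of the separate groups. Multiplying a kernel by it therefore changes a norm estimate only by a constant. We call this \emph{separating variables}. In the same way, $\|\psi m\|_{\Sch_p}\lesssim_\psi\|m\|_{\Sch_p}$ for $\psi\in C_c^\infty(\R^n)$.

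\subsection{Fourier-Wigner multipliers and Schur multipliers}
The map $\F_W$ is unitary from $\cS^2$ onto $L^2(\R^{2d})$. It satisfies
\begin{equation}\label{eq:twisted}
\F_W(TS)(z)=\int\F_W(T)(z-w)e^{\pi i\sigma(z,w)}\F_W(S)(w)\,dw,
\end{equation}
where $\sigma((x,\xi),(x',\xi'))=x'\cdot\xi-x\cdot\xi'$; see \cite{Folland}. The next proposition adapts the transference argument of Neuwirth and Ricard \cite{NR}.

\begin{prop}\label{prop:transfer}
If $m\in C_b(\R^{2d})$ and $1<p<\infty$, then $\sup_{R>0}\|m(\cdot/R)\|_{\mathfrak M_p}=\|m\|_{\Sch_p}$.
\end{prop}
\begin{proof}
Let $\pi(T)$ be the operator on $L^2(\R^{2d})$ whose kernel appears in \eqref{eq:twisted}. It is unitarily equivalent to left multiplication by $T$ on $\cS^2$. For a ball $B$ we have $\|1_B\pi(T)\|_2^2=|B|\|T\|_2^2$. Factorising a trace class operator into two Hilbert-Schmidt operators and interpolating, we see that $J_pT=|B|^{-1/p}1_B\pi(T)1_B$ satisfies $\|J_pT\|_p\le\|T\|_p$.

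Let $T,S\in\cS^1$. Average the kernels of $J_pT$ and $J_{p'}S$ over a fine partition of $B$, which does not increase their norms, and apply the definition of $\|m\|_{\Sch_p}$. Passing to the limit in the partition gives
\[
\left|\int m(z)\F_W(T)(z)\overline{\F_W(S)(z)}\,\frac{|B\cap(B+z)|}{|B|}\,dz\right|\le\|m\|_{\Sch_p}\|T\|_p\|S\|_{p'} .
\]
Letting $B$ increase to $\R^{2d}$ shows that $\|m\|_{\mathfrak M_p}\le\|m\|_{\Sch_p}$. The right hand side is invariant under dilations.

For the converse we may assume $p\ge2$, by duality. Given points $z_i,w_j$, choose orthonormal families $f_i$ and $g_j$, and put $E_{ij}=\rho(Rz_i)f_i\otimes\rho(Rw_j)g_j$. Both shifted families are asymptotically orthonormal, so $\|\sum a_{ij}E_{ij}\|_p\to\|(a_{ij})\|_p$ as $R\to\infty$. The function $|\F_W(E_{ij})|$ is the translate of $|\F_W(f_i\otimes g_j)|$ by $R(z_i-w_j)$. By dominated convergence,
\[
\mathfrak T_{m(\cdot/R)}E_{ij}-m(z_i-w_j)E_{ij}\to0
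\]
in $\cS^2$, and hence in $\cS^p$. This proves the reverse inequality.
\end{proof}

\subsection{Oscillatory integrals}
Let $F$ be a real smooth function of $(u,v)\in\R^k\times\R^k$, and let $L\ge1$. By a \emph{kernel with phase $F$} we mean
\begin{equation}\label{eq:kernel}
\int e^{iLsF(u,v)}b(u,v,s)\,ds,
\end{equation}
where $b$ is uniformly smooth and supported in a fixed bounded set on which $|s|\sim1$. Multiplying $F$ by a uniformly smooth function of modulus $\sim1$ only changes the amplitude. Where $|F|\gtrsim1$, the kernel is $O(L^{-N})$ for every $N$. We need two standard estimates.

\begin{lemma}[{\cite[Chapter XI, \S3]{Stein}}]\label{lem:radon}
Suppose that $F$ is uniformly smooth and that
\[
\left|\det\begin{pmatrix}F&(\nabla_vF)^T\\ \nabla_uF&\nabla^2_{uv}F\end{pmatrix}\right|\gtrsim1
\]
on the support of $b$. Then \eqref{eq:kernel} has norm $O(L^{-(k+1)/2})$ on $L^2(\R^k)$.
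\end{lemma}

The second is the estimate for two-sided folds \cite{MT,PS}. We recall its proof, since we need the constant to be uniform.

\begin{lemma}\label{lem:fold}
Let $\vartheta$ and $b$ be uniformly smooth on a fixed square in $\R^2$, with $\vartheta$ real and $b$ supported in the interior. Put $H=\partial_1\partial_2\vartheta$. Suppose that either $|H|\gtrsim1$ on the square, or both $|\partial_1H|\gtrsim1$ and $|\partial_2H|\gtrsim1$ on the square. Then the kernel $e^{i\mu\vartheta}b$ has norm $O(|\mu|^{-1/3})$ on $L^2(\R)$.
\end{lemma}
\begin{proof}
We may assume $\mu\ge1$. In the first case, H\"ormander's theorem \cite[Chapter IX, \S1]{Stein} gives $O(\mu^{-1/2})$. In the second case, decompose smoothly according to the dyadic size of $H$. The part where $|H|\lesssim\mu^{-1/3}$ has norm $O(\mu^{-1/3})$ by Schur's test.

Cut the part where $|H|\sim h\ge\mu^{-1/3}$ into squares of side $\sim h$, with $O(1)$ squares in each row and column. Rescale one square to unit size, and remove the terms of the phase which depend on a single variable. The phase becomes $\mu h^3$ times a uniformly smooth function whose mixed derivative is of size $1$. This part therefore has norm $O(h(\mu h^3)^{-1/2})$, and the sum over $h$ is $O(\mu^{-1/3})$.
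\end{proof}

Finally, let $k\ge2$. By the Funk-Hecke formula, a kernel $f(\gamma)$ on $S^{k-1}$, where $\gamma$ is the angle between the two points, acts on spherical harmonics of degree $\nu$ as multiplication by
\begin{equation}\label{eq:funk}
c_k\int_0^\pi f(\gamma)P_\nu(\cos\gamma)\sin^{k-2}\gamma\,d\gamma .
\end{equation}
Here $P_\nu$ is the Gegenbauer polynomial with $P_\nu(1)=1$. On $[\pi/4,3\pi/4]$ it has the classical expansion
\begin{equation}\label{eq:gegen}
P_\nu(\cos\gamma)=(1+\nu)^{-(k-2)/2}\sum_\pm a_\nu^\pm(\gamma)e^{\pm i\nu\gamma},
\end{equation}
with $a^\pm_\nu$ uniformly smooth. See \cite[\S8.21]{Szego}, or apply the WKB method to the Gegenbauer equation.

\section{Oscillating matrices and their basic properties}\label{sec:matrices}
Let $k=n-1\ge2$ and $Q_0=[0,\varepsilon_0)^k$, where $\varepsilon_0>0$ is small and depends only on $n$. We treat two phases at once, each with an associated exponent $\kappa$:
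\[
\Phi(x,y)=\sqrt{1-|x-y|^2},\quad\kappa=\frac k2-\frac13,\qquad\text{or}\qquad
\Phi(x,y)=x\cdot y,\quad\kappa=\frac{k-1}2 .
\]
In both cases $0<\kappa<k-1$. Put
\[
p_0=2+\frac2{k-\kappa}<4,\qquad\beta=\frac{\kappa}{k-\kappa}=p_0\,\delta(p_0).
\]
Thus $p_0=2+12/(3n-1)$ in the first case, and $p_0=2(n+2)/n$ in the second.

Let $A=(a_{xy})$ be a finite matrix whose rows and columns are labelled by points of $Q_0$, with repetitions allowed. For $\lambda\ge2$ and $0\le t\le1$, define
\[
W_t=e^{i\lambda t\Phi}\circ A=\big(e^{i\lambda t\Phi(x,y)}a_{xy}\big).
\]
We write $W_t^{IJ}$ for the block with rows in $I$ and columns in $J$. For a matrix-valued function of $t$, we set $\|W\|_p^p=\int_0^1\|W_t\|_p^p\,dt$. Our goal is the following local smoothing estimate.

\begin{prop}\label{prop:smoothing}
For $2\le p<\infty$ and $\varepsilon>0$,
\[
\|W\|_p\lesssim_{p,\varepsilon}\lambda^{\max\{\delta(p),\,\kappa(1/2-1/p)\}+\varepsilon}\|A\|_p .
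\]
\end{prop}

Unless stated otherwise, we assume from now on that $\|A\|_\infty\le1$.

\begin{lemma}\label{lem:block}
If $I$ and $J$ are cubes of sides $\ell_1$ and $\ell_2$, then $\|W_t^{IJ}\|_\infty\lesssim(1+\lambda\ell_1\ell_2)^{k/2}$.
\end{lemma}
\begin{proof}
Fix $x_0\in I$ and $y_0\in J$. When both cubes are rescaled to unit size, the function
\begin{equation}\label{eq:mixed}
(\ell_1\ell_2)^{-1}\big(\Phi(x,y)-\Phi(x_0,y)-\Phi(x,y_0)+\Phi(x_0,y_0)\big)
\end{equation}
is uniformly smooth. Phases which depend on a single variable act as diagonal unitaries. Hence the case $\lambda\ell_1\ell_2\le1$ follows by separating variables. In general, divide $J$ into $O((1+\lambda\ell_1\ell_2)^k)$ cubes to which this case applies. A row of $N$ contractions has norm at most $N^{1/2}$, which gives the claim.
\end{proof}

We fix a Whitney decomposition of $Q_0\times Q_0$, stopped at the first side length below $1/\lambda$. It is a partition into products $I\times I'$ of dyadic subcubes of equal side. There are $O(\log\lambda)$ side lengths, and each cube occurs in $O(1)$ pairs. Except at the smallest side length, $\dist(I,I')$ is at least the side length and is comparable to it.

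Consider two Whitney pairs $(I,I')$ and $(J,J')$, of sides $\ell_1$ and $\ell_2$. Put
\[
\ell=\ell_1\ell_2,\qquad K=\lambda\ell\le\lambda .
\]
If $K\ge1$, then both pairs are separated. Let $\chi_0\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$, and let $\chi(s)=\chi_0(s)-\chi_0(2s)$. Let $P_t$ be a matrix with rows in $I'$ and columns in $I$, and let $G_t$ be a matrix with rows in $J'$ and columns in $J$. For dyadic $M\ge1$, define
\[
\Lambda_M(P,G)=\int_0^1\!\!\int_0^1\chi(M(t-t'))\Big\langle e^{i\lambda(t-t')\Phi}\circ\big(P_{t'}W^{IJ}_{t'}\big),\,W^{I'J'}_tG_t\Big\rangle_{\cS^2}\,dt'\,dt .
\]
The geometry of the surface enters only through the next proposition. It is proved in Section \ref{sec:sphere} for the first phase and in Section \ref{sec:flat} for the second.

\begin{prop}\label{prop:key}
If $1\le M\le K$, then
\[
|\Lambda_M(P,G)|\lesssim(\log\lambda)\,\lambda^\kappa M^{k-1-\kappa}\|P\|_2\|G\|_2 .
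\]
\end{prop}

Assuming this, we estimate triple products. For $\tau>0$, let $X^\flat$ denote the matrix $X$ with all singular values larger than $\tau$ replaced by zero. It is obtained from $X$ by multiplying by a projection, either on the left or on the right.

\begin{lemma}\label{lem:triple}
For any two Whitney pairs and any $\tau>0$,
\[
\big\|(W^{IJ})^\flat\,(W^{I'J})^*\,(W^{I'J'})^\flat\big\|_2^2\lesssim(\log\lambda)\,\lambda^\beta\tau^{6-p_0}\|A_{I'J}\|_2^2 .
\]
\end{lemma}
\begin{proof}
Write $X_t=(W_t^{IJ})^\flat$ and $Y_t=(W_t^{I'J'})^\flat$. By Lemma \ref{lem:block}, both have operator norm at most $\tau_1=\min\{\tau,C(1+K)^{k/2}\}$. On Hilbert-Schmidt matrices $Z$ with rows in $I'$ and columns in $J$, define two maps into $L^2([0,1];\cS^2)$ by
\[
(\mathbf lZ)_t=Y_t^*\,(e^{i\lambda t\Phi}\circ Z),\qquad(\mathbf rZ)_t=(e^{i\lambda t\Phi}\circ Z)\,X_t^* .
\]
We claim that
\begin{equation}\label{eq:theta}
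\|\mathbf l\mathbf r^*\|\le\Theta:=C(\log\lambda)\,\tau_1^2\big(\lambda^\kappa\tau_1^{-2}\big)^{1/(k-\kappa)}=C(\log\lambda)\,\lambda^\beta\tau_1^{4-p_0}.
\end{equation}
If $\tau_1^2\lesssim\lambda^\kappa$, this follows from $\|\mathbf l\|,\|\mathbf r\|\le\tau_1$. Otherwise $K\ge1$, and $\tau_1^2\lambda^{-\kappa}\lesssim K^{k-\kappa}$. We can then choose a dyadic number $1\le N\le K$ with $N^{k-\kappa}\sim\tau_1^2\lambda^{-\kappa}$. We have
\[
(\mathbf l\mathbf r^*P)_t=Y_t^*\int_0^1e^{i\lambda(t-t')\Phi}\circ(P_{t'}X_{t'})\,dt' .
\]
Insert the partition
\[
1=\chi_0(N(t-t'))+\sum_{1\le M<N}\chi(M(t-t')).
\]
The first term gives an operator of norm $O(N^{-1}\tau_1^2)$, by Schur's test in $t$. The other terms are covered by Proposition \ref{prop:key}, because the projections defining $X$ and $Y$ can be absorbed into $P$ and $G$. Their sum has norm $O((\log\lambda)\lambda^\kappa N^{k-1-\kappa})$. By the choice of $N$, this proves \eqref{eq:theta}.

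Now split $Z=A_{I'J}$ as $Z_1+Z_2$, using the spectral projections of $\mathbf r^*\mathbf r$ for $[0,\Theta]$ and $(\Theta,\infty)$. Then $\|\mathbf rZ_1\|_2\le\Theta^{1/2}\|Z\|_2$. Moreover, $Z_2=\mathbf r^*P$ for some $P$ with $\|P\|_2\le\Theta^{-1/2}\|Z\|_2$. Hence \eqref{eq:theta} gives $\|\mathbf lZ_2\|_2\le\Theta^{1/2}\|Z\|_2$.

The adjoint of the triple product is $Y^*(\mathbf rZ_1)+(\mathbf lZ_2)X^*$, so its norm is at most $2\tau_1\Theta^{1/2}\|Z\|_2$. Since $\tau_1\le\tau$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:smoothing}]
We first keep the assumption $\|A\|_\infty\le1$. Applying the Whitney decomposition to both rows and columns gives
\[
W_tW_t^*W_t=\sum_{(I,I')}\sum_{(J,J')}W_t^{IJ}\,(W_t^{I'J})^*\,W_t^{I'J'} .
\]
Let $s\ge1$ and $\tau=Hs$, where $H\ge1$ is chosen below. Let $T_t$ be the sum obtained by applying $\flat$ to the two outer factors of every term. Truncation changes a block $X$ by a matrix of rank at most $\tau^{-p_0}\|X\|_{p_0}^{p_0}$. By \eqref{eq:blocks},
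\[
\int_0^1\rank(W_tW_t^*W_t-T_t)\,dt\lesssim(\log\lambda)^2\,\tau^{-p_0}\|W\|_{p_0}^{p_0}.
\]
For fixed $\ell_1$ and $\ell_2$, each block $I\times J'$ receives $O(1)$ terms, and different blocks are orthogonal in $\cS^2$. Lemma \ref{lem:triple} therefore gives
\[
\|T\|_2^2\lesssim(\log\lambda)^5\lambda^\beta\tau^{6-p_0}\|A\|_2^2 .
\]
The singular values of $W_tW_t^*W_t$ are the cubes of those of $W_t$. It follows from \eqref{eq:rank} that
\[
s^{p_0}\int_0^1\#\{j:s_j(W_t)>s\}\,dt\lesssim(\log\lambda)^5\Big(H^{-p_0}\|W\|_{p_0}^{p_0}+H^{6-p_0}\lambda^\beta\|A\|_2^2\Big).
\]
Singular values below $1$ contribute at most $\|A\|_2^2$ to $\|W\|_{p_0}^{p_0}$. By Lemma \ref{lem:block}, the remaining ones occupy $O(\log\lambda)$ dyadic intervals. Sum over these intervals, and take $H$ to be a large multiple of $(\log\lambda)^3$. The first term on the right can then be absorbed, and we obtain
\[
\|W\|_{p_0}^{p_0}\lesssim(\log\lambda)^{C}\lambda^\beta\|A\|_2^2 .
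\]

In particular, $\|W\|_{p_0}\lesssim\lambda^{\delta(p_0)+\varepsilon}j^{1/p_0}$ when $A$ is a partial isometry of rank $j$. A general matrix can be written as $\sum_j(s_j(A)-s_{j+1}(A))V_j$, where $V_j$ is a partial isometry of rank $j$. Hence $A\mapsto W$ has norm $O(\lambda^{\delta(p_0)+\varepsilon})$ from the Lorentz class $\cS^{p_0,1}$ to $L^{p_0}([0,1];\cS^{p_0})$.

The same map is an isometry for $p=2$, and it has norm $O(\lambda^{k/2})$ for $p=\infty$. Since $\delta(p_0)=\kappa(1/2-1/p_0)$ and $\delta(\infty)=k/2$, real interpolation gives the proposition for $p\ne p_0$. Interpolating between exponents close to $p_0$ gives the remaining case.
\end{proof}

We end the section with the part of the proof of Proposition \ref{prop:key} which is common to both phases. For $x\in I$ and $y'\in J'$, put
\[
\alpha_t(x')=\overline{W_t(x',y')}\,P_t(x',x),\qquad\omega_t(y)=W_t(x,y)\,\overline{G_t(y',y)},
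\]
and extend these functions by zero for $t\notin[0,1]$. We use $W_t=e^{i\lambda(t-t')\Phi}\circ W_{t'}$ to exchange the times of the two matrices in $\Lambda_M$. This gives
\begin{equation}\label{eq:expanded}
\Lambda_M=\sum_{x,y'}\iint\chi(M(t-t'))\sum_{x'\in I',\,y\in J}e^{i\lambda(t-t')(\Phi(x',y)-\Phi(x,y)-\Phi(x',y'))}\alpha_{t'}(x')\,\omega_t(y)\,dt'\,dt .
\end{equation}
Let $L=K/M\ge1$. Regard $\alpha_t$ as a finite sum of point masses in the variable $u=x'/\ell_1$, and $\omega_t$ as such a sum in the variable $v=y/\ell_2$. For a measure $\alpha$, define the translation invariant norm
\[
\|\alpha\|_*=\|(1-L^{-2}\Delta)^{-k}\alpha\|_{L^2(\R^k)} .
\]

\begin{lemma}\label{lem:star}
For every $t$,
\[
\sum_{x,y'}\|\alpha_t\|_*^2\lesssim K^k\|P_t\|_2^2,\qquad\sum_{x,y'}\|\omega_t\|_*^2\lesssim K^k\|G_t\|_2^2 .
\]
\end{lemma}
\begin{proof}
The operator $(1-L^{-2}\Delta)^{-k}$ is convolution with a function $g$ such that $|g(u)|\lesssim L^k(1+L|u|)^{-k-1}$. Let $g_u$ be the diagonal matrix with entries $g(u-x'/\ell_1)$. The first sum equals
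\[
\int_{\R^k}\big\|(W_t^{I'J'})^*g_uP_t\big\|_2^2\,du .
\]
Divide $I'$ into cubes $c$ of side $\sim\ell_1/L$. Lemma \ref{lem:block} gives $\|W_t^{cJ'}\|_\infty\lesssim M^{k/2}$. By the triangle inequality and the Cauchy-Schwarz inequality, the integrand is bounded by a constant times
\[
M^kL^{2k}\sum_c\big(1+L\dist(u,c/\ell_1)\big)^{-k-1}\|1_cP_t\|_2^2 .
\]
Its integral is $O(M^kL^k\|P_t\|_2^2)$, as required. The second sum is treated in the same way.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:schur}}\label{sec:sphere}
In this section $\Phi(x,y)=\sqrt{1-|x-y|^2}$. For fixed $x$ and $y'$, the inner sum in \eqref{eq:expanded} is a Radon transform between two unit spheres. It has a fold, and it degenerates further as $\ell\to0$. A rotational symmetry allows us to control both effects by an estimate in one dimension.

Fix two separated Whitney pairs, and points $x\in I$ and $y'\in J'$. Let $x'$ and $y$ range over the concentric $3/2$-dilates of $I'$ and $J$, and put
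\[
\Psi=\Phi(x',y)-\Phi(x,y)-\Phi(x',y')+\Phi(x,y').
\]
As in \eqref{eq:mixed}, the function $\Psi/\ell$ is uniformly smooth in $u=(x'-x)/\ell_1$ and $v=(y-y')/\ell_2$.

\begin{lemma}\label{lem:spheres}
Uniformly in $c\in\R$, a kernel with phase $\Psi/\ell-c$, supported in this region, has norm $O(L^{-k/2}(L\ell)^{-1/3})$ on $L^2(\R^k)$.
\end{lemma}
\begin{proof}
We may assume $|c|\lesssim1$, since the kernel is otherwise $O(L^{-N})$. We first put the phase in a normal form. Let $\Omega(\xi)=(\xi,\sqrt{1-|\xi|^2})\in S^{n-1}$, and set
\[
\Omega_1=\Omega(x'-y'),\qquad\Omega_2=\Omega(x-y),\qquad\zeta=\Omega(x-y')-\ell c\,e_n,\qquad D=|\zeta| .
\]
Then $D=1+O(\ell)$ and $\Omega_1+\Omega_2-\zeta=(x'-y,\ \Phi(x',y)-\Psi+\ell c)$. Hence
\[
|\Omega_1+\Omega_2-\zeta|^2-1=-(\Psi-\ell c)\big(2\Phi(x',y)-\Psi+\ell c\big),
\]
and the last factor is close to $2$.

Rotate so that $\zeta=De_n$, and use stereographic coordinates
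\[
\Omega_1=\frac{(2U,1-|U|^2)}{1+|U|^2},\qquad\Omega_2=\frac{(2V,1-|V|^2)}{1+|V|^2}.
\]
A direct computation gives
\begin{multline*}
(1+|U|^2)(1+|V|^2)\big(|\Omega_1+\Omega_2-\zeta|^2-1\big)\\
=8U\cdot V+(D-1)(D-3)+(D^2-1)(|U|^2+|V|^2)+(D+1)(D+3)|U|^2|V|^2 .
\end{multline*}
We have $|x'-x|\sim\ell_1$ and $|y-y'|\sim\ell_2$. Also, $\zeta/D$ lies within $O(\ell)$ of $\Omega(x-y')$, and $\ell\le\varepsilon_0\min\{\ell_1,\ell_2\}$. Therefore $|U|\sim\ell_1$ and $|V|\sim\ell_2$.

The maps $u\mapsto U/\ell_1$ and $v\mapsto V/\ell_2$ are uniformly smooth diffeomorphisms with uniformly smooth inverses. We call the new variables $u$ and $v$ again, and divide by $8\ell$. It remains to treat kernels with phase
\begin{equation}\label{eq:normal}
F(u,v)=u\cdot v+a\big(1+\epsilon_1|u|^2+\epsilon_2|v|^2\big)+b|u|^2|v|^2,\qquad|u|,|v|\sim1,
\end{equation}
where
\[
a=\frac{(D-1)(D-3)}{8\ell}=O(1),\qquad\epsilon_j=\frac{D+1}{D-3}\,\ell_j^2,\qquad b=\frac{(D+1)(D+3)}8\,\ell\sim\ell .
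\]
Choose $a_0>0$ small, depending only on $n$. Then take $\varepsilon_0$ small compared with $a_0$.

Suppose first that $|a|\ge a_0$. The determinant in Lemma \ref{lem:radon} equals $a+O(\varepsilon_0^2)$. The norm is therefore $O(L^{-(k+1)/2})$, which is better than required.

Suppose now that $|a|<a_0$. Let $r_1=|u|$ and $r_2=|v|$, and let $\gamma$ be the angle between $u$ and $v$. Then $F=r_1r_2(\cos\gamma-\cos\vartheta)$, where
\[
\vartheta(r_1,r_2)=\frac\pi2+\arcsin\frac{a(1+\epsilon_1r_1^2+\epsilon_2r_2^2)+br_1^2r_2^2}{r_1r_2}
\]
is close to $\pi/2$. The kernel is $O(L^{-N})$ unless $\gamma\in[\pi/3,2\pi/3]$. Near this interval we may replace the phase by $\gamma-\vartheta$. After separating variables in the amplitude, it suffices to consider the kernel
\[
h\big(L(\gamma-\vartheta(r_1,r_2))\big)\chi_1(\gamma)
\]
on a fixed annulus. Here $\chi_1\in C_c^\infty(\pi/4,3\pi/4)$, and $\widehat h$ is uniformly smooth and supported where $|s|\sim1$.

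This kernel commutes with rotations. By \eqref{eq:funk} and \eqref{eq:gegen}, it acts on spherical harmonics of degree $\nu$ through the radial kernel
\[
L^{-1}(1+\nu)^{-(k-2)/2}\sum_\pm e^{\pm i\nu\vartheta}B^\pm(\vartheta),\qquad B^\pm(\vartheta)=\int h(z)e^{\pm i\nu z/L}A_\nu^\pm(\vartheta+z/L)\,dz,
\]
where $A_\nu^\pm(\gamma)=c_k\chi_1(\gamma)a_\nu^\pm(\gamma)\sin^{k-2}\gamma$. The functions $B^\pm$ are uniformly smooth. Unless $\nu\sim L$, all moments of $h(z)e^{\pm i\nu z/L}$ vanish, and Taylor expansion of $A_\nu^\pm$ gives $B^\pm=O(L^{-N})$. It remains to show, for $\nu\sim L$, that $e^{\pm i\nu\vartheta}B^\pm(\vartheta)$ has norm $O((\nu\ell)^{-1/3})$.

Put $\varsigma=|a|+b\gtrsim\ell$ and $a'=a/\varsigma$. Then $\vartheta=\pi/2+\varsigma\vartheta_1$, where $\vartheta_1$ is uniformly smooth. Up to an error $O(a_0^2+\varepsilon_0^2)$ in $C^3$, it equals
\[
\frac{a'}{r_1r_2}+(1-|a'|)\,r_1r_2 .
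\]
The mixed derivative of this function is $H=a'(r_1r_2)^{-2}+1-|a'|$. If $|a'|$ is below a suitable constant, then $H\ge1/2$ everywhere. Otherwise $|\partial_1H|\gtrsim1$ and $|\partial_2H|\gtrsim1$ everywhere. Both alternatives are stable under the small error. Lemma \ref{lem:fold}, with $\mu=\pm\nu\varsigma$, now gives the required bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key} for the sphere]
Fix $x$ and $y'$. The integral in \eqref{eq:expanded} is a convolution in time. By Plancherel's theorem, it is an integral over a frequency variable of bilinear forms in the time Fourier transforms of $\alpha$ and $\omega$. For each frequency, the kernel of the form is
\[
M^{-1}\int\chi(s)e^{iLs(\Psi/\ell-c)}\,ds
\]
for some $c\in\R$. Multiply it by smooth cutoffs which equal $1$ on $I'\times J$, and apply $(1-L^{-2}\Delta_u)^k(1-L^{-2}\Delta_v)^k$. The result is still $M^{-1}$ times a kernel with phase $\Psi/\ell-c$.

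By Lemma \ref{lem:spheres}, each form has norm $O(M^{-1}L^{-k/2}(L\ell)^{-1/3})$ with respect to $\|\cdot\|_*$ in both arguments. The Cauchy-Schwarz inequality and Lemma \ref{lem:star} therefore bound $|\Lambda_M(P,G)|$ by a constant times $\|P\|_2\|G\|_2$ times
\[
M^{-1}L^{-k/2}(L\ell)^{-1/3}K^k=M^{k-1}L^\kappa\ell^{-1/3}=\lambda^\kappa M^{k-1-\kappa}\ell^{\kappa-1/3}.
\]
Since $\kappa\ge2/3$, the last factor is at most $1$.
\end{proof}

Proposition \ref{prop:smoothing} is now proved for the sphere, and we can deduce the theorems.

\begin{proof}[Proof of Theorem \ref{thm:schur}]
By duality we may assume $p\ge2$. Up to a function in $C_c^\infty$, the multiplier $m_\delta$ is a finite sum of rotations of functions
\[
m(\xi)=\psi(\xi)\,g\big(\sqrt{1-|\xi'|^2}-\xi_n\big).
\]
Here $\psi$ is smooth and supported within $\varepsilon_0/4$ of $e_n$, and $g(s)$ is $s_+^\delta$ times a smooth cutoff. In particular, $|\widehat g(t)|\lesssim(1+|t|)^{-1-\delta}$.

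Group the rows and columns according to a grid of side $\varepsilon_0/4$ in the first $k$ coordinates. The matrix $m\circ A$ is supported on $O(1)$ block diagonals. By \eqref{eq:blocks} and translation invariance, we may therefore assume that the rows and columns are labelled by points $(x,x_n)$ and $(y,y_n)$ with $x,y\in Q_0$.

Remove $\psi$, and expand $g$ as a Fourier integral. The factors $e^{-itx_n}$ and $e^{ity_n}$ are diagonal unitaries. Hence
\[
\|m\circ A\|_p\lesssim\int_{\R}(1+|t|)^{-1-\delta}\|e^{it\Phi}\circ A\|_p\,dt .
\]
By H\"older's inequality and Proposition \ref{prop:smoothing}, the range $|t|\sim\lambda$ contributes at most a constant times
\[
\lambda^{-\delta}\lambda^{\max\{\delta(p),\,\kappa(1/2-1/p)\}+\varepsilon}\|A\|_p .
\]
Negative $t$ are handled by complex conjugation, and $|t|\le2$ by taking $\lambda=2$. Since $\kappa=(3n-5)/6$, condition \eqref{eq:range} makes the sum over dyadic $\lambda$ converge.
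\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In the stated range of $p$, condition \eqref{eq:range} reduces to $\delta>\delta(p)$. The uniform bound follows from Theorem \ref{thm:schur} and Proposition \ref{prop:transfer}.

The operators $T$ with $\F_W(T)\in C_c^\infty(\R^{2d})$ are dense in $\cS^p$. For such $T$, we have $\F_W(B_R^\delta T)\to\F_W(T)$ in the Schwartz topology, and hence $B_R^\delta T\to T$ in $\cS^1$. Together with the uniform bound, this gives convergence for every $T\in\cS^p$.

Conversely, if the means converge on $\cS^p$, then $B_R^\delta$ is bounded on $\cS^p$ for some $R$. By \cite[Theorem 1.1]{Sam}, the function $m_\delta$ is then an $L^p(\R^{2d})$ multiplier. Hence $\delta>\delta(p)$ by \cite{Herz}.
\end{proof}

\section{Paraboloids and a Nikodym estimate for matrices}\label{sec:flat}
We now take $\Phi(x,y)=x\cdot y$. For this phase the analogue of \eqref{eq:normal} is $u\cdot v+a$, which degenerates completely at $a=0$. We compensate by using the full strength of the hypothesis $\|A\|_\infty\le1$. The following lemma takes the place of the planar Kakeya estimate in the hairbrush argument.

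\begin{lemma}\label{lem:planar}
Let $\|A\|_\infty\le1$, and let $\xi_x$ and $r_y$ be real numbers with $|\xi_x|\le\Xi$ and $|r_y|\lesssim1$. Then, for all scalars $c_y$,
\[
\int_0^1\sum_x\Big|\sum_ya_{xy}c_ye^{it\xi_xr_y}\Big|^2dt\lesssim\log(2+\Xi)\sum_y|c_y|^2 .
\]
\end{lemma}
\begin{proof}
Consider the rows with $|\xi_x|\sim2^j$, where $j\ge1$. Write $r_y=2^{-j}(l_y+e_y)$, with $l_y\in\mathbb Z$ and $|e_y|\le1$. The factor $e^{it2^{-j}\xi_xe_y}$ is removed by separating variables.

For each row, the frequencies $2^{-j}\xi_xl$, $l\in\mathbb Z$, are separated by $\gtrsim1$. By almost orthogonality in $t$, these rows contribute at most a constant times
\[
\sum_l\sum_x\Big|\sum_{y:\,l_y=l}a_{xy}c_y\Big|^2\le\sum_y|c_y|^2 .
\]
The rows with $|\xi_x|\lesssim1$ satisfy the same bound, by separating variables. Summing over $j$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key} for $\Phi(x,y)=x\cdot y$]
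Fix $y'\in J'$, and let $x_0$ be the centre of $I'$. Write
\[
x'=x_0+\ell_1u,\qquad x=x_0+\ell_1\tilde x,\qquad y=y'+\ell_2v_y,
\]
so that $|\tilde x|\lesssim1$ and $|v_y|\sim1$. Put $g_y(t)=e^{i\lambda tx_0\cdot(y-y')}\overline{G_t(y',y)}$. Up to the unimodular factor $e^{i\lambda t'x\cdot y'}$, the coefficient of $\alpha_{t'}(x')$ in \eqref{eq:expanded} is
\[
H_x(t',u)=\sum_ya_{xy}e^{iKt'\tilde x\cdot v_y}\int\chi(M(t-t'))e^{iK(t-t')u\cdot v_y}g_y(t)\,dt .
\]
Choose a Schwartz function $\eta$, with Fourier support in the unit ball, such that $\eta\ge1$ on $[-1/2,1/2]^k$. As a function of $u$, the product $\eta H_x$ has Fourier support in a ball of radius $O(L)$. Hence
\[
\Big|\sum_{x'}\alpha_{t'}(x')H_x(t',u)\Big|\lesssim\|\alpha_{t'}/\eta\|_*\,\|\eta H_x(t',\cdot)\|_{L^2}.
\]
The factor $1/\eta$ can be absorbed into $P$. We will prove that
\begin{equation}\label{eq:hair}
\int_0^1\sum_x\|\eta H_x(t',\cdot)\|_{L^2}^2\,dt'\lesssim(\log\lambda)\,M^{k-1}K^{-1}\sum_y\|g_y\|_{L^2}^2 .
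\end{equation}
Together with Lemma \ref{lem:star}, this gives
\[
|\Lambda_M(P,G)|\lesssim(\log\lambda)^{1/2}(KM)^{(k-1)/2}\|P\|_2\|G\|_2 .
\]
That is the required estimate, since $K\le\lambda$ and $\kappa=k-1-\kappa=(k-1)/2$.

Group the columns according to the direction of $v_y$, using caps of radius $1/L$. The term of $\eta H_x$ indexed by $y$ has Fourier support within distance $1$ of $\{sv_y:|s|\sim L\}$. The contributions of different caps are therefore almost orthogonal. Divide each cap into $O(M^{k-1})$ caps of radius $1/K$, and apply the Cauchy-Schwarz inequality. It now suffices to prove \eqref{eq:hair}, without the factor $M^{k-1}$, when
\[
v_y=r_y\theta+K^{-1}e_y,\qquad r_y\sim1,\qquad|e_y|\lesssim1,
\]
for a fixed unit vector $\theta$.

Restrict $u$ to a unit cube at distance $D$ from the origin. Losses which are polynomial in $1+D$ are harmless, because $\eta$ decays rapidly. We remove the factor $e^{i(t'\tilde x+(t-t')u)\cdot e_y}$ by separating the variables $(t',\tilde x,u)$ from $(t,e_y)$. We remove $\chi(M(t-t'))$ by writing $\chi$ as a Fourier integral. Both steps only multiply $g_y$ by unimodular functions. With $h=u\cdot\theta$, what remains is
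\[
\int_{|h|\lesssim1+D}\int_0^1\sum_x\Big|\sum_ya_{xy}c_y(h)e^{it'K(\tilde x\cdot\theta-h)r_y}\Big|^2dt'\,dh,\qquad c_y(h)=\int g_y(t)e^{itKr_yh}\,dt .
\]
Apply Lemma \ref{lem:planar} for each $h$. By Plancherel's theorem, $\int|c_y(h)|^2dh\lesssim K^{-1}\|g_y\|_{L^2}^2$, and \eqref{eq:hair} follows.
\end{proof}

This completes the proof of Proposition \ref{prop:smoothing}. For the phase $x\cdot y$, translations and dilations show that $Q_0$ may be replaced by any bounded set.

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Repeat the proof of Theorem \ref{thm:schur}, with $q(\xi')$ in place of $\sqrt{1-|\xi'|^2}$ and $g(-s)$ in place of $g(s)$. We have $q(x-y)=q(x)+q(y)+x\cdot\tilde y$, where $\tilde y$ depends linearly on $y$. The first two terms contribute diagonal unitaries. After relabelling the columns by $\tilde y$, Proposition \ref{prop:smoothing} applies with $p_0=2(n+2)/n$.
\end{proof}

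The same proposition has a consequence for positive matrices in which no oscillation is visible.

\begin{corollary}\label{cor:nikodym}
Let $n\ge3$, $r=(n+2)/n$ and $\lambda\ge2$. Let $X_1,\dots,X_{n-1}$ be commuting Hermitian matrices of norm at most $\lambda$, and put $U_y=e^{iy\cdot X}$. For any finite family of positive matrices $B_j$ and points $y_j$ in the unit ball,
\[
\int_0^1\Big\|\sum_jU_{ty_j}B_jU_{ty_j}^*\Big\|_r^r\,dt\lesssim_\varepsilon\lambda^{(n-2)/n+\varepsilon}\Big\|\sum_jB_j\Big\|_r^r .
\]
\end{corollary}
\begin{proof}
Diagonalise $X$, and label the rows by the joint eigenvalues of $X/\lambda$. Let $A$ be the block row $(B_1^{1/2},B_2^{1/2},\dots)$, with the columns of the $j$th block labelled by $y_j$. Then $AA^*=\sum_jB_j$ and $W_tW_t^*=\sum_jU_{ty_j}B_jU_{ty_j}^*$. Apply Proposition \ref{prop:smoothing} with $p=2r$.
\end{proof}

\begin{remark}
Conjugation by $U_y$ plays the part of translation by $y$. Each $B_j$ thus represents a family of parallel tubes of width $1/\lambda$, and the corollary compares their overlap at a typical time with their overlap at time zero. The exponents are those of the dual form of Wolff's Nikodym maximal estimate \cite{Wolff}. The planar noncommutative Kakeya estimate is due to Lai \cite{Lai}.
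\end{remark}

The only reason that Theorem \ref{thm:schur} stops short of $2(n+2)/n$ is the fold in Lemma \ref{lem:spheres}, which gives the exponent $1/3$ in place of $1/2$. For paraboloids, the proof of Corollary \ref{cor:nikodym} shows that extending the sharp form of Proposition \ref{prop:smoothing} to smaller $p$ would improve Wolff's exponent for matrices. The conjectured exponent $p=2n/(n-1)$ corresponds to the following question.

\begin{question}
Does Corollary \ref{cor:nikodym} hold for $r=n/(n-1)$ with the constant $O_\varepsilon(\lambda^\varepsilon)$?
\end{question}

\end{document}
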